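\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\boldA}{\mathbf{A}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Lip}{\mathrm{Lip}}

\title[Optimal estimates for multiple operator integrals]{Optimal weak $(1,1)$ and Schatten estimates for multiple operator integrals of divided differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

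\begin{document}

\begin{abstract}
Let $f:\R\to\mathbb C$ have a bounded $n$-th derivative and let $1\le p_1,\ldots,p_n<\infty$ satisfy $\sum_l p_l^{-1}=1$. We prove that the multiple operator integral of the divided difference $f^{[n]}$ maps $\cS_{p_1}\times\ldots\times\cS_{p_n}$ to the weak trace class $\cS_{1,\infty}$, uniformly in the underlying self-adjoint operators. This solves a problem of Caspers, Sukochev and Zanin, who treated $|t|t^{n-1}$ and its smoothings. We also determine the best constant for all exponents, up to a factor depending only on $n$, both in this estimate and in the Potapov--Skripka--Sukochev estimate with values in $\cS_p$, $p>1$. The proof reduces divided differences to paraproducts of non-commutative martingales.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge1$. Let $f:\R\to\mathbb C$ be a function whose $n$-th order divided difference $f^{[n]}$ is bounded. Each tuple $\boldA=(A_0,\ldots,A_n)$ of bounded self-adjoint operators on a separable infinite dimensional Hilbert space then gives a multiple operator integral $T^{\boldA}_{f^{[n]}}:\cS_2\times\ldots\times\cS_2\to\cS_2$. We study the following question of Caspers, Sukochev and Zanin \cite[Problem 1]{CSZ}.

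\medskip
\noindent{\bf Problem.} Find the functions $f$ and the exponents $1\le p_1,\ldots,p_n<\infty$ with $\sum_l p_l^{-1}=1$ for which all the maps
\begin{equation}\label{Eqn=Problem}
T^{\boldA}_{f^{[n]}}:\cS_{p_1}\times\ldots\times\cS_{p_n}\to\cS_{1,\infty}
\end{equation}
are bounded.
\medskip

For $n=1$ every Lipschitz function has this property \cite{CPSZ}. Tian \cite{Tian} recently extended that theorem to linear Schur multipliers of H\"ormander--Mikhlin type. For $n\ge2$ the bound \eqref{Eqn=Problem} was proved in \cite{CSZ} for
\[
a(t)=|t|t^{n-1}
\]
and for the $C^{n+1}$-functions equal to $a$ outside $[-1,1]$. The target cannot be replaced by $\cS_1$ in general \cite{Davies,CLPST}, although it can under additional Besov regularity, see \cite{CH}.

If $\frac1p=\sum_l\frac1{p_l}<1$, then $T^{\boldA}_{f^{[n]}}$ is bounded into $\cS_p$ by the theorem of Potapov, Skripka and Sukochev \cite{PSS}. For $n=1$ the best constant has order $pp'$ \cite{CMPS}, where $p'$ is the conjugate exponent. For $n\geq 2$, Caspers and Reimann \cite{CR1,CR2} gave explicit upper bounds and showed that the best constant has order $p'p^n$ when $p_1=\ldots=p_n$.

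We solve the Problem, and we find the order of the best constant for all exponents in both estimates. Let $1\le p_1,\ldots,p_m<\infty$ and $\theta_l=1/p_l$ satisfy $\sum_l\theta_l=1$. Write $\theta_{ij}=\theta_{ji}=\theta_{i+1}+\ldots+\theta_j$ for $i\le j$, and set
\[
\kappa(\theta)=\frac1{\theta(1-\theta)},\qquad
K(p_1,\ldots,p_m)=\max_{1\le i\le m}\ \prod_{1\le j\le m,\ j\ne i}\kappa(\theta_{ij}).
\]
If $m$ points cut a circle of length one into consecutive arcs of lengths $\theta_1,\ldots,\theta_m$, then $\kappa(\theta_{ij})$ is comparable to the reciprocal distance between the $i$-th and the $j$-th point. The constant $K$ is invariant under cyclic rotation and under reversal of its arguments.

Let $\Lip_n$ be the space of $f\in C^{n-1}(\R)$ such that $f^{(n-1)}$ is Lipschitz, with Lipschitz constant $\Vert f^{(n)}\Vert_\infty$.

\begin{thm}\label{Thm=Main}
There are constants $c_n,C_n>0$ with the following properties. Let $1\le p_1,\ldots,p_n<\infty$ with $\frac1p=\sum_l\frac1{p_l}\le1$, let $f\in\Lip_n$ and let $\boldA$ be a tuple of bounded self-adjoint operators.
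\begin{enumerate}[\rm(i)]
\item If $p=1$, then
\[
\Vert T^{\boldA}_{f^{[n]}}:\cS_{p_1}\times\ldots\times\cS_{p_n}\to\cS_{1,\infty}\Vert\le C_nK(p_1,\ldots,p_n)\Vert f^{(n)}\Vert_\infty .
\]
\item If $p>1$, then
\[
\Vert T^{\boldA}_{f^{[n]}}:\cS_{p_1}\times\ldots\times\cS_{p_n}\to\cS_p\Vert\le C_nK(p',p_1,\ldots,p_n)\Vert f^{(n)}\Vert_\infty .
\]
\item For $f=a$ the supremum over $\boldA$ of the left hand side is at least $c_nK(p_1,\ldots,p_n)$ in {\rm(i)} and at least $c_nK(p',p_1,\ldots,p_n)$ in {\rm(ii)}.
\end{enumerate}
\end{thm}

It is classical that $f\in\Lip_n$ if and only if $f^{[n]}$ is bounded on tuples of distinct points. So (i) covers every function for which the Problem is posed. Up to factors depending on $m$, the constant $K(p_1,\ldots,p_m)$ is at most $p_1\cdots p_m$, and it has this order when $m\le3$. For $m\ge4$ it can be much smaller: if $\frac1r+\frac1q=\frac12$, then $K(r,q,r,q)$ has order $q$ as $q\to\infty$. The constant $K(p',np,\ldots,np)$ has order $p'p^n$, which recovers the result of \cite{CR2} quoted above. We do not track the dependence on $n$.

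We comment on the proof. In \cite{CR2} the multiple operator integral is expressed through integrals of compositions of linear Schur multipliers. Since $\cS_{1,\infty}$ is not normable, linear weak type estimates do not pass through such integrals. We use instead a series of martingale paraproducts which converges fast enough to be summed in $\cS_{1,\infty}$. Block filtrations built from adjacent dyadic grids were used for linear multipliers in \cite{Tian}, and the expansion is in the spirit of dyadic representation theorems such as the one in \cite{DLMV}. Each paraproduct is estimated by iterating Stein's inequality, with a weak type inequality in the last step. Two further tools give the optimal constants: a factorization of martingale differences (Lemma \ref{Lem=LogDet}) and a weighted square function estimate (Lemma \ref{Lem=Four}).

\medskip
\noindent{\it Structure.} Section \ref{Sect=Prelim} contains preliminaries. Section \ref{Sect=Reduction} reduces divided differences to model operators, and Section \ref{Sect=Mart} proves the martingale estimates. Parts (i) and (ii) of Theorem \ref{Thm=Main} are proved in Section \ref{Sect=Main}. Section \ref{Sect=Lower} proves (iii) and gives an application to Taylor remainders.

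\section{Preliminaries}\label{Sect=Prelim}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $n$.

\subsection{Non-commutative $L_p$-spaces}
Let $\cN$ be a finite dimensional C$^*$-algebra with a faithful trace $\tau$, not necessarily normalized. Let $\Vert\cdot\Vert_p$ be the associated norms, let $\mu(t;y)$ be the singular value function \cite{FK}, and put $\Vert y\Vert_{1,\infty}=\sup_{t>0}t\mu(t;y)$.

We call $y$ \emph{tame} if $\mu(C;y)\le C$ for a constant $C$ depending only on $n$. The basic inequalities for $\mu$ give the following rules. Sums and products of boundedly many tame elements are tame. If $\Vert y\Vert_p\lesssim1$ for some $p\in[1,\infty]$, then $y$ is tame. If $q$ is a projection with $\tau(1-q)\le1$, and $qy$ or $qyq$ is tame, then $y$ is tame.

\begin{rmk}\label{Rmk=Scale}
Let $T$ be multilinear and $\sum_lp_l^{-1}=1$. Suppose that $T(x_1,\ldots,x_n)$ is tame whenever all $\Vert x_l\Vert_{p_l}\le1$, and that this holds with the same $C$ for each of the traces $c\tau$, $c>0$. In terms of $\tau$ this says $\mu(C/c;T(x_1,\ldots,x_n))\le Cc\prod_l\Vert x_l\Vert_{p_l}$. Hence $\Vert T(x_1,\ldots,x_n)\Vert_{1,\infty}\le C^2\prod_l\Vert x_l\Vert_{p_l}$.
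\end{rmk}

The commutative case of the next lemma goes back to \cite{SW}.

\begin{lem}\label{Lem=Sum}
If $\Vert y_l\Vert_{1,\infty}\le\gamma_l$ and $\sum_l\gamma_l=1$, then $\Vert\sum_ly_l\Vert_{1,\infty}\le2\sum_l\gamma_l\log(e/\gamma_l)$.
\end{lem}
\begin{proof}
Fix $t>0$ and put $z_l=y_l\chi_{[0,1/t]}(|y_l|)$. The support of $y_l-z_l$ has trace at most $t\gamma_l$, and $\mu(s;z_l)\le\min(1/t,\gamma_l/s)$. Therefore
\[
t\mu\Big(2t;\sum_ly_l\Big)\le t\mu\Big(t;\sum_lz_l\Big)\le\sum_l\int_0^t\mu(s;z_l)\,ds\le\sum_l\gamma_l\log(e/\gamma_l).\qedhere
\]
\end{proof}

\subsection{Square functions and martingales}
For a sequence $z=(z_k)_{k=1}^N$ in $\cN$ let $\row(z)=\sum_kz_k\otimes e_{1k}$ and $\col(z)=\sum_kz_k\otimes e_{k1}$. Their $L_p$-norms for $\tau\otimes{\rm Tr}$ are denoted by $\Vert z\Vert_{\row,p}$ and $\Vert z\Vert_{\col,p}$. With independent random signs $r_k$, put $\Vert z\Vert_{\Rad,p}=(\mathbb E\Vert\sum_kr_kz_k\Vert_p^p)^{1/p}$. H\"older's inequality gives
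\begin{equation}\label{Eqn=Pair}
\Big\Vert\sum_ky_kz_k\Big\Vert_1\le\Vert y\Vert_{\Rad,p}\Vert z\Vert_{\Rad,p'} .
\end{equation}
We use the following parts of the non-commutative Khintchine inequalities \cite{LPP,PX}:
\begin{gather}
\max(\Vert z\Vert_{\row,p},\Vert z\Vert_{\col,p})\le\Vert z\Vert_{\Rad,p},\qquad 2\le p<\infty,\label{Eqn=Kh1}\\
\Vert z\Vert_{\Rad,p}\le\inf_{z=z'+z''}\big(\Vert z'\Vert_{\row,p}+\Vert z''\Vert_{\col,p}\big)\lesssim\Vert z\Vert_{\Rad,p},\qquad1\le p\le2.\label{Eqn=Kh2}
\end{gather}

A filtration is a chain $\cN_0\subseteq\ldots\subseteq\cN_N$ of unital $*$-subalgebras of $\cN$. We write $E_k$ for the trace preserving conditional expectations and $d_k=E_k-E_{k-1}$. Sums over $k$ run from $1$ to $N$. For positive elements $w,\alpha,\beta$ we abbreviate $E_kw$ by $w_k$, and so on. The Cauchy--Schwarz inequality for $E_k$ reads
\begin{equation}\label{Eqn=CS}
E_k(yz)=E_k(yy^*)^{1/2}\,c\,E_k(z^*z)^{1/2}\quad\text{for a contraction }c\in\cN_k .
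\end{equation}
Junge's version of Doob's inequality \cite{Junge} gives, for $w\ge0$ and $1+\frac1n\le p\le\infty$, an element $\widehat w$ such that
\begin{equation}\label{Eqn=Doob}
w_k\le\widehat w\quad(0\le k\le N),\qquad\Vert\widehat w\Vert_p\lesssim\Vert w\Vert_p .
\end{equation}

\subsection{Multiple operator integrals and reduction to matrices}\label{Sect=Matrices}
For $f\in\Lip_n$ the divided difference $f^{[n]}$ is defined and continuous outside the diagonal $\Delta=\{t_0=\ldots=t_n\}$. On $\Delta$ we allow it to be any Borel function bounded by $\Vert f^{(n)}\Vert_\infty$. This includes the conventions of \cite{PSS} and \cite{CSZ}.

As in \cite{CSZ} we use the multiple operator integrals of \cite{CLS}. Thus $\phi\mapsto T^{\boldA}_\phi$ is the weak-$*$ continuous linear map, defined on $L_\infty$ of the product of scalar spectral measures of the $A_j$, such that
\[
T^{\boldA}_{\phi_0\otimes\ldots\otimes\phi_n}(x_1,\ldots,x_n)=\phi_0(A_0)x_1\phi_1(A_1)\cdots x_n\phi_n(A_n),\qquad x_l\in\cS_2 .
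\]
Norms are computed on $x_l\in\cS_2\cap\cS_{p_l}$.

\begin{lem}\label{Lem=Matrices}
It suffices to prove Theorem \ref{Thm=Main} {\rm(i), (ii)} for $\boldA=(A,\ldots,A)$ on a finite dimensional Hilbert space, with $f^{[n]}=0$ on $\Delta$.
\end{lem}
\begin{proof}
Replacing $A_j$ by $A=\bigoplus_lA_l$ and $x_l$ by $e_{l-1,l}\otimes x_l$ reduces matters to a single operator \cite[Section 2.3]{CSZ}. Let $P_\lambda$ be its eigenprojections and $\mathcal E(x)=\sum_\lambda P_\lambda xP_\lambda$. The product measure on $\Delta$ is carried by the eigenvalues. So the diagonal contributes $g(A)\mathcal E(x_1)\cdots\mathcal E(x_n)$ with $g(t)=f^{[n]}(t,\ldots,t)$. Its $\cS_p$-norm is at most $\Vert f^{(n)}\Vert_\infty\prod_l\Vert x_l\Vert_{p_l}$. As $K\ge1$, we may take $f^{[n]}=0$ on $\Delta$.

Now $f^{[n]}(\lfloor mt_0\rfloor/m,\ldots,\lfloor mt_n\rfloor/m)\to f^{[n]}(t)$ boundedly and pointwise. Hence the multiple operator integrals for $\lfloor mA\rfloor/m$, evaluated at fixed $x_l$, converge weakly in $\cS_2$ to the one for $A$. Singular values are lower semicontinuous for this convergence, so we may assume that $\sigma(A)$ is finite. Finally, compress the $x_l$ by finite rank projections that commute with $A$ and increase to $1$.
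\end{proof}

\section{A reduction of divided differences to paraproducts}\label{Sect=Reduction}

\begin{dfn}\label{Dfn=Model}
Let $\cM$ be a full matrix algebra and $\tau$ a positive multiple of its trace. Let $\cZ_0\supseteq\ldots\supseteq\cZ_N$ be commutative unital $*$-subalgebras. Their commutants $\cM_k=\cZ_k'$ form a filtration. A \emph{coefficient} is a sequence $b=(b_k)_{k=1}^N$ of contractions $b_k\in\cZ_{k-1}$. A \emph{model operator} is a map
\[
T(x_1,\ldots,x_n)=\sum_kb_{0,k}E_k(x_1)b_{1,k}\cdots E_k(x_n)b_{n,k}
\]
with coefficients $b_0,\ldots,b_n$ such that, with $b_{-1}:=b_n$, the set
\[
\cD=\{0\le j\le n: b_{j-1,k}b_{j,k}=0\text{ for all }k\}
\]
has at least two elements.
\end{dfn}

Note that $b_k$ lies in the centre of $\cM_{k-1}$. Also
\begin{equation}\label{Eqn=Average}
E_{k-1}(y)=\int uyu^*\,du ,
\end{equation}
where $du$ is the Haar measure of the unitary group of $\cZ_{k-1}$.

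\begin{prop}\label{Prop=Reduction}
Let $A\in\cM$ be self-adjoint, let $\Vert f^{(n)}\Vert_\infty\le1$ and let $f^{[n]}=0$ on $\Delta$. Then $T^{(A,\ldots,A)}_{f^{[n]}}=C\sum_l\gamma_lT_l$ with model operators $T_l$ and numbers $\gamma_l>0$, where $C\lesssim1$, $\sum_l\gamma_l=1$ and $\sum_l\gamma_l\log(e/\gamma_l)\lesssim1$.
\end{prop}
\begin{proof}
\emph{Step 1: localization.} Choose $\rho\in C_c^\infty(\R)$ with $\sum_{l\in\mathbb Z}\rho(t-l)=1$. Choose $\psi_1,\ldots,\psi_n\in C_c^\infty(\R^n)$ such that $|u_v|\ge1$ on the support of $\psi_v$ and $\sum_v\sum_{i\in\mathbb Z}\psi_v(2^{-i}u)=1$ for $u\ne0$. The functions
\[
\Psi_{i,l,v}(t)=\rho(2^{-i}t_0-l)\,\psi_v\big(2^{-i}(t_1-t_0,\ldots,t_n-t_{n-1})\big)
\]
add up to the indicator function of $\R^{n+1}\setminus\Delta$. We keep only the finitely many that do not vanish identically on $\sigma(A)^{n+1}$.

Consider the two dyadic grids $\{2^i([0,1)+l+(-1)^i\varepsilon/3):i,l\in\mathbb Z\}$, $\varepsilon=0,1$, cf.\ \cite{Mei}. At scale $2^i$ their endpoints are at least $2^i/3$ apart. So every interval shorter than $2^i/3$ lies in an interval of length $2^i$ of one of the grids. Hence there is an integer $m_0=m_0(n)\ge1$ such that each $\Psi=\Psi_{i,l,v}$ is supported in $I^{n+1}$ for a grid interval $I$ of length $2^{i+m_0}$. We assign one such $I$ to $\Psi$. Each $I$ is assigned $\lesssim1$ times.

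Let $\sigma_I:I\to[0,1)$ be the increasing affine bijection. We claim that, in the variables $s_j=\sigma_I(t_j)$, the function $f^{[n]}\Psi$ on $I^{n+1}$ has the form
\begin{equation}\label{Eqn=Wiener}
\Phi(s)=\int_{\R^{n+1}}e^{\mathrm i\langle\xi,s\rangle}d\nu(\xi),\qquad\int(1+|\xi|)^{1/4}d|\nu|(\xi)\lesssim1 .
\end{equation}
Subtract from $|I|^{-n}f\circ\sigma_I^{-1}$ its Taylor polynomial of degree $n-1$ at $0$, and multiply by a fixed smooth cut-off which is $1$ near $[0,1]$. The resulting function $g$ satisfies $g^{[n]}(s)=f^{[n]}(t)$ on $I^{n+1}\setminus\Delta$ and $\Vert g^{(n-1)}\Vert_2+\Vert g^{(n)}\Vert_2\lesssim1$. By Plancherel and Cauchy--Schwarz, $\int(1+|\xi|)^{1/4}|\widehat{g^{(n-1)}}(\xi)|\,d\xi\lesssim1$. The Hermite--Genocchi formula expresses $g^{[n-1]}$ as an integral of $g^{(n-1)}$ over convex combinations of the nodes. So $g^{[n-1]}$, in any $n$ of the variables $s_j$, has the form \eqref{Eqn=Wiener}. Now
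\[
\Phi(s)=\big(g^{[n-1]}((s_j)_{j\ne v-1})-g^{[n-1]}((s_j)_{j\ne v})\big)\,\frac{\Psi(t)}{s_v-s_{v-1}} .
\]
As a function of $s$, the last factor is a translate of one of $n$ fixed functions in $C_c^\infty(\R^{n+1})$. The form \eqref{Eqn=Wiener} is stable under products, and the claim follows.

\emph{Step 2: discretization.} For $m\ge m_0$ let $\Phi_m(s)=\Phi((2^{-m}\lfloor2^ms_j\rfloor)_j)$, and let $\Phi_{m_0-1}=0$. Then $\Phi=\sum_{m\ge m_0}(\Phi_m-\Phi_{m-1})$. Let $\mathcal B_m$ be the compact set of products $b_0(s_0)\cdots b_n(s_n)$ on $[0,1)^{n+1}$ in which $|b_j|\le1$ and $b_j$ is constant on dyadic intervals of length $2^{-m}$. For a single exponential $e^{\mathrm i\langle\xi,s\rangle}$ and $m>m_0$, changing one variable at a time shows that the corresponding difference lies in $C\min(1,2^{-m}|\xi|)\operatorname{conv}\mathcal B_m$. By \eqref{Eqn=Wiener},
\[
\Phi_m-\Phi_{m-1}\in C2^{-m/4}\operatorname{conv}\mathcal B_m,\qquad m\ge m_0 .
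\]
By Carath\'eodory's theorem $M_m=2^{m(n+1)+1}+1$ terms suffice in this convex combination. The $\ell$-th largest weight is at most $1/\ell$. Hence
\[
\Phi_m-\Phi_{m-1}=C2^{-m/4}\sum_{\ell=1}^{M_m}\ell^{-1}B_{m,\ell},\qquad B_{m,\ell}\in\mathcal B_m .
\]
We have $|s_v-s_{v-1}|\ge2^{-m_0}$ on the support of $\Phi$. So $\Phi=\sum_Q\Phi\chi_Q$, where $Q=J_0\times\ldots\times J_n$ runs over the products of dyadic subintervals of $[0,1)$ of length $2^{-m_0}$ that are not all equal. Note that $B_{m,\ell}\chi_Q\in\mathcal B_m$.

\emph{Step 3: regrouping.} Divide the functions $\Psi$ into $\lesssim1$ families, so that the intervals assigned within a family are distinct and belong to one grid. Fix a family, fix $Q,m,\ell$, and fix the residue of $\log_2|I|$ modulo $m$. The relevant intervals have lengths $2^{r+mk}$, $1\le k\le N$, for suitable integers $r$ and $N$. Their contribution to $f^{[n]}$ is
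\[
C2^{-m/4}\ell^{-1}\sum_I\prod_{j=0}^nb_{I,j}(t_j).
\]
Here $|b_{I,j}|\le1$, and $b_{I,j}$ is supported in $\sigma_I^{-1}(J_j)$ and constant on grid intervals of length $2^{-m}|I|$. Let $\cZ_k$ be the span of the projections $\chi_I(A)$ over all intervals of the grid with $|I|=2^{r+mk}$. Put $b_{j,k}=\sum_{|I|=2^{r+mk}}b_{I,j}(A)\in\cZ_{k-1}$. The multiple operator integral of $\sum_I\prod_jb_{I,j}(t_j)$ is then the operator in Definition \ref{Dfn=Model}. Its set $\cD$ contains each $j$ with $J_{j-1}\ne J_j$, where $J_{-1}=J_n$, and there are at least two such $j$.

Each weight $\gamma=2^{-m/4}\ell^{-1}$ occurs $\lesssim m$ times, and $\log M_m\lesssim m$. Thus the sum of $\gamma\log(e/\gamma)$ over all terms is $\lesssim\sum_mm^32^{-m/4}$. It remains to normalize the weights.
\end{proof}

\section{Martingale estimates}\label{Sect=Mart}

\subsection{General filtrations}
Let $(\cN_k)$ be any filtration. For $w\ge0$ put
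\[
V_k(w)=1+w_{k-1}+w_k .
\]

\begin{lem}\label{Lem=LogDet}
If $\Vert y\Vert_2,\Vert z\Vert_2\le1$, then $d_k(yz)=V_k(yy^*)^{1/2}\delta_kV_k(z^*z)^{1/2}$ with $\delta_k\in\cN_k$ and $\sum_k\Vert\delta_k\Vert_2^2\le16$.
\end{lem}
\begin{proof}
For self-adjoint $d$ the quantity $\Vert W^{-1/2}dW^{-1/2}\Vert_2^2=\tau(W^{-1}dW^{-1}d)$ is decreasing in $W>0$. Let $w\ge0$, $W_s=1+w_{k-1}+s\,d_kw$ and $h(s)=-\tau(\log W_s)$ for $0\le s\le1$. Then $h'(0)=-\tau((1+w_{k-1})^{-1}d_kw)=0$. Since $W_s\le V_k(w)$,
\[
h''(s)=\tau(W_s^{-1}\,d_kw\,W_s^{-1}\,d_kw)\ge\Vert V_k(w)^{-1/2}\,d_kw\,V_k(w)^{-1/2}\Vert_2^2 .
\]
We apply Taylor's formula and sum over $k$ to get
\[
\sum_k\Vert V_k(w)^{-1/2}\,d_kw\,V_k(w)^{-1/2}\Vert_2^2\le2\tau(\log(1+w_0))-2\tau(\log(1+w_N))\le2\tau(w).
\]
Use this in $M_2(\cN)$ for
\[
0\le w=\begin{pmatrix}yy^*&yz\\z^*y^*&z^*z\end{pmatrix}\le2\begin{pmatrix}yy^*&0\\0&z^*z\end{pmatrix}.
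\]
By monotonicity we may replace $V_k(w)$ by $2\operatorname{diag}(V_k(yy^*),V_k(z^*z))$. The upper right corner gives the lemma.
\end{proof}

Let $w\ge0$ with $\tau(w)\le1$. Cuculescu's projections \cite{Cuc} are defined by $q_{-1}=1$ and $q_k=q_{k-1}\chi_{[0,1]}(q_{k-1}w_kq_{k-1})\in\cN_k$. Put $q=q_N$ and $\pi_k=q_{k-1}-q_k$. Then $q_kw_kq_k\le1$, $q_kw_k\pi_k=0$ and $\tau(\pi_k)\le\tau(\pi_kw)$. Consequently
\begin{equation}\label{Eqn=Cuc}
\tau(1-q)\le1,\qquad q_kV_k(w)q_k\le3,\qquad\sum_k\tau(\pi_kV_k(w))\le3 .
\end{equation}

The next lemma is a variant of Randrianantoanina's theorem on martingale transforms \cite{Ran}. The splitting in its proof is that of \cite{PR}.

\begin{lem}\label{Lem=Transform}
Let $R_k:\cN_k\to\cN_k$ be $\cN_{k-1}$-bimodule maps that are contractive for all $L_p$-norms, and let $R=\sum_kd_kR_kd_k$. Then $\Vert Rx\Vert_{1,\infty}\lesssim\Vert x\Vert_1$, and $\Vert Rx\Vert_p\lesssim\kappa(1/p)\Vert x\Vert_p$ for $1<p<\infty$.
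\end{lem}
\begin{proof}
Let $w\ge0$ with $\tau(w)\le1$. Write $q_{k-1}(d_kw)q_{k-1}=g_k+h_k$, where
\[
g_k=q_k(d_kw)q_k,\qquad h_k=\pi_kw_k\pi_k-\pi_kw_{k-1}q_{k-1}-q_kw_{k-1}\pi_k .
\]
Lemma \ref{Lem=LogDet} and \eqref{Eqn=Cuc} give $\sum_k\Vert g_k\Vert_2^2\lesssim1$. Also $\sum_k\Vert h_k\Vert_1\le\sum_k(\tau(\pi_kw)+2\tau(\pi_k))\le3$. By bimodularity,
\[
q(Rw)q=q\Big(\sum_kd_kR_kg_k+\sum_kd_kR_kh_k\Big)q .
\]
The first sum is bounded in $L_2$ by orthogonality, and the second is bounded in $L_1$. So $Rw$ is tame, and Remark \ref{Rmk=Scale} gives the weak type estimate. As $R$ is a contraction on $L_2$, Marcinkiewicz interpolation gives the bound $C/(p-1)$ for $1<p\le2$. The adjoint of $R$ has the same form, which settles $p>2$.
\end{proof}

\subsection{Stein inequalities with coefficients}
From now until the end of Section \ref{Sect=Main} we work in the setting of Definition \ref{Dfn=Model}. The next proof uses Bourgain's argument for Stein's inequality \cite{Bourgain}.

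\begin{cor}\label{Cor=Stein}
Let $b,b'$ be coefficients and $1<p<\infty$. For each $X\in\{\Rad,\row,\col\}$,
\[
\Vert(b_kd_k(x)b_k')_k\Vert_{\Rad,p}\lesssim\kappa(1/p)\Vert x\Vert_p,\qquad
\Vert(b_kE_k(z_k)b_k')_k\Vert_{X,p}\lesssim\kappa(1/p)\Vert z\Vert_{X,p}.
\]
\end{cor}
\begin{proof}
The first estimate is Lemma \ref{Lem=Transform} with $R_k(y)=\pm b_kyb_k'$. For the second take the filtration $\cN_k=L_\infty(r_1,\ldots,r_k)\otimes\cM_k$, and let $R_k(y)$ be the part of $b_kyb_k'$ that is odd in $r_k$. Then $R(\sum_kr_kz_k)=\sum_kr_kb_kE_k(z_k)b_k'$, which gives the case $X=\Rad$. Applying this case to $z_k\otimes e_{1k}$ and to $z_k\otimes e_{k1}$ gives the other two.
\end{proof}

We need three weak type substitutes, with constants that stay bounded as the exponent tends to $1$.

\begin{lem}\label{Lem=Weak}
Let $n\ge2$, let $1\le s\le n$ and let $b,b'$ be coefficients.
\begin{enumerate}[\rm(i)]
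\item If $\Vert z\Vert_{\row,s}\le1$, then $\row(b_kE_kz_k)$ is tame.
\item If $\Vert z\Vert_{\Rad,1}\le1$, then $\sum_kb_kd_k(z_k)b_k'$ is tame.
\item Let $s>1$, and let $Z_k\in\cM_k$ satisfy $\Vert(u_kZ_k)_k\Vert_{\Rad,s'}\le1$ for every coefficient $u$. Suppose that $Y_k=E_kz_k$ with $\Vert z\Vert_{\Rad,s}\le1$, or that $Y_k=d_kx$ with $\Vert x\Vert_s\le1$. Then $\sum_kb_kY_kZ_k$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
For $s\ge2$, (i) and (iii) follow from Corollary \ref{Cor=Stein} and \eqref{Eqn=Pair}. So let $s<2$.

Call a sequence $Y$ \emph{admissible} if $Y_k=V_k(w)^{1/2}\delta_k$ with $w\ge0$, $\tau(w)\le1$ and $\sum_k\Vert\delta_k\Vert_2^2\lesssim1$. Take Cuculescu's projections for $w$ and write $q_{k-1}Y_k=q_kY_k+\pi_kY_k$. By \eqref{Eqn=Cuc},
\[
\sum_k\Vert q_kY_k\Vert_2^2\lesssim1,\qquad\sum_k\Vert\pi_kY_k\Vert_1\le\sum_k\tau(\pi_kV_k(w))^{1/2}\Vert\delta_k\Vert_2\lesssim1 .
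\]
We have $qb_kY_k=qb_kq_{k-1}Y_k$ and $qb_kd_k(Y_k)=qb_kd_k(q_{k-1}Y_k)$. So, after multiplication by $q$ on the left, each of
\begin{equation}\label{Eqn=Adm}
\row(b_kY_k)\qquad\text{and}\qquad\sum_kb_kd_k(Y_k)b_k'
\end{equation}
is the sum of an $L_2$-bounded and an $L_1$-bounded element. For the second one we use the orthogonality of martingale differences. Thus both elements in \eqref{Eqn=Adm} are tame when $Y$ is admissible.

(i) Let $\gamma=(\sum_kz_kz_k^*)^{1/2}$, $w=\gamma^s$ and $v_k=(1+w)^{-1/2}z_k$. Then
\[
\sum_k\Vert v_k\Vert_2^2=\tau\big(\gamma^2(1+\gamma^s)^{-1}\big)\le\tau(\gamma^s)\le1 .
\]
By \eqref{Eqn=CS}, $E_kz_k=(1+w_k)^{1/2}c_kE_k(v_k^*v_k)^{1/2}$ with contractions $c_k$. Hence $(E_kz_k)_k$ is admissible.

(ii) By \eqref{Eqn=Kh2} and by taking adjoints we may assume that $\Vert z\Vert_{\row,1}\le1$. Then $(E_kz_k)_k$ is admissible, and $d_kz_k=d_kE_kz_k$.

(iii) By \eqref{Eqn=Kh1}, $\col(Z)$ is tame. Let $r=s/(2-s)$, the conjugate exponent of $s'/2$. For $\beta\ge0$ we have
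\begin{equation}\label{Eqn=Beta}
\sum_k\tau(Z_k^*\beta Z_k)=\sum_k\tau(Z_k^*\beta_kZ_k)\le\Vert\beta\Vert_r,\qquad\sum_k\tau(Z_k^*\beta_{k-1}Z_k)\le\Vert\beta\Vert_r .
\end{equation}
The first estimate follows from H\"older's inequality and \eqref{Eqn=Kh1}. The second follows by applying the first to $(u_kZ_k)_k$ and averaging as in \eqref{Eqn=Average}.

Let $Y_k=E_kz_k$. By \eqref{Eqn=Kh2} we may assume that $\Vert z\Vert_{\row,s}\le1$ or $\Vert z\Vert_{\col,s}\le1$. In the row case the sum is the product of $\row(b_kY_k)$ and $\col(Z)$, which is tame by (i). In the column case let $\gamma=(\sum_kz_k^*z_k)^{1/2}$ and $\beta=\gamma^{2-s}$. Then $\Vert\beta\Vert_r\le1$ and $z_k=v_k\beta^{1/2}$ with $\sum_k\Vert v_k\Vert_2^2=\tau(\gamma^s)\le1$. Since $Y_kZ_k=E_k(v_k\beta^{1/2}Z_k)$, \eqref{Eqn=Beta} gives $\sum_k\Vert Y_kZ_k\Vert_1\le1$.

Finally let $Y_k=d_kx$. We may assume $x\ge0$. Put $x'=x\chi_{[0,1]}(x)$ and $x''=x-x'$. Since $\Vert x'\Vert_2\le1$, the element $\row(b_kd_kx')$ is tame, and hence so is the contribution of $x'$. Write $x''=w^{1/2}\beta^{1/2}$ with $w=(x'')^s$ and $\beta=(x'')^{2-s}$. Then $\tau(\beta)\le\tau(w)\le1$ and $\Vert\beta\Vert_r\le1$. By Lemma \ref{Lem=LogDet} the contribution of $x''$ is
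\[
\row\big(b_kV_k(w)^{1/2}\delta_k\big)\,\col\big(V_k(\beta)^{1/2}Z_k\big).
\]
The row is tame by admissibility. The squared modulus of the column is $\sum_kZ_k^*Z_k+\sum_kZ_k^*(\beta_{k-1}+\beta_k)Z_k$, which is tame by \eqref{Eqn=Beta}.
\end{proof}

\section{Main results}\label{Sect=Main}

\subsection{Three estimates for products of martingales}
Let $\theta_0,\ldots,\theta_n\ge0$ have sum $1$ and let $\Vert x_j\Vert_{1/\theta_j}\le1$. Put $\theta(I)=\sum_{j\in I}\theta_j$. To each index $j$ we assign one of the \emph{types} $E_k$, $E_{k-1}$, $d_k$, and accordingly we put $\xi_{j,k}=E_kx_j$, $E_{k-1}x_j$ or $d_kx_j$ for all $k$. For arbitrary coefficients $b_0,\ldots,b_n$ define
\[
X_k[i,j]=b_{i-1,k}\xi_{i,k}b_{i,k}\cdots\xi_{j,k}b_{j,k}\in\cM_k,\qquad\Lambda=\sum_k\tau\big(\xi_{0,k}X_k[1,n]\big).
\]
We call $\Lambda$ a \emph{form}. The class of forms is invariant under cyclic rotation of the indices and, by taking adjoints, under reversal. When the exponent of a norm is omitted, it is the one given by H\"older's inequality.

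\begin{lem}\label{Lem=Chain}
Let $I_1\subset\ldots\subset I_m$ be intervals in $\{1,\ldots,n\}$ with $|I_l|=l$ and $0<\theta(I_l)<1$. Suppose that the index in $I_1$ has type $d_k$. Then
\[
\Vert(X_k[I_m])_k\Vert_{\Rad}\lesssim\prod_{l=1}^m\kappa(\theta(I_l)).
\]
If $m=n$ and the index $0$ also has type $d_k$, then $|\Lambda|$ satisfies the same bound.
\end{lem}
\begin{proof}
By \eqref{Eqn=Average}, a factor $E_{k-1}x_j$ is an average of factors $u_kE_k(x_j)u_k^*$, and the $u_k$ can be absorbed in the coefficients. Also $d_k=E_k-E_{k-1}$. So we may assume that all indices in $I_m\setminus I_1$ have type $E_k$. For such indices
\[
X_k[i,j]=b_{i-1,k}E_k\big(x_iX_k[i+1,j]\big),\quad\text{respectively}\quad X_k[i,j]=E_k\big(X_k[i,j-1]x_j\big)b_{j,k}.
\]
The first claim follows by induction from H\"older's inequality and Corollary \ref{Cor=Stein}.

For $n=1$ the second claim is Lemma \ref{Lem=Transform}. For $n\ge2$ we may assume by symmetry that $I_{n-1}=[1,n-1]$. Then $\Lambda=\sum_k\tau(b_{n,k}d_k(x_0)\,X_k[1,n-1]x_n)$. Apply \eqref{Eqn=Pair}, Corollary \ref{Cor=Stein} and the first claim, and note that $\kappa(\theta_0)=\kappa(\theta(I_n))$.
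\end{proof}

Lemma \ref{Lem=Chain} alone does not give the optimal constants. The gain comes from the next lemma, in which the obvious bound $\theta^{-1}$ improves to order $\theta^{-1/2}$ for fixed $\eta>0$. Its proof combines positivity with telescoping, a device familiar from commutative paraproducts \cite{Kovac}. Set
\[
G(\theta,\eta)=\min\big\{\theta^{-1},\ (\theta\eta(\theta+\eta))^{-1/2}\big\},\qquad G(\theta,0)=\theta^{-1}.
\]

\begin{lem}\label{Lem=Four}
Let $\theta>0$ and $\eta\ge0$ satisfy $2\theta+\eta\le1$ and $\theta+\eta\le\frac n{n+1}$. Let $\Vert x\Vert_{1/\theta}\le1$, let $\alpha\ge0$ with $\Vert\alpha\Vert_{1/\eta}\le1$, and let $b$ be a coefficient. Then, with $\frac1r=\theta+\frac\eta2$,
\[
\Vert(b_kd_k(x)\alpha_{k-1}^{1/2})_k\Vert_{\row,r}\lesssim G(\theta,\eta).
\]
\end{lem}
\begin{proof}
The row norm does not decrease if $\alpha_{k-1}$ is replaced by the majorant $\widehat\alpha$ from \eqref{Eqn=Doob}. Since $r\ge2$, \eqref{Eqn=Kh1} and Corollary \ref{Cor=Stein} give the bound $C\theta^{-1}$. This proves the lemma unless $\theta<\min(\eta,\frac1{2n+2})$, which we now assume. Then $\zeta=1-2\theta-\eta\ge\frac1{2n+2}$. By duality it suffices to show, for $\beta\ge0$ with $\Vert\beta\Vert_{1/\zeta}\le1$, that
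\begin{equation}\label{Eqn=Four}
\sum_k\tau\big(\beta_kb_kd_k(x)\alpha_{k-1}d_k(x^*)b_k^*\big)\lesssim\theta^{-1}\eta^{-2}.
\end{equation}

Consider forms in the four cyclically ordered variables $\beta,x,\alpha,x^*$. Call such a form \emph{good} if at least two variables have type $d_k$ and one of these is $\alpha$ or $\beta$. Every good form is $\lesssim\theta^{-1}\eta^{-2}$ in modulus. Indeed, apply Lemma \ref{Lem=Chain} with that variable in position $0$. The factor from $I_1$ is $\lesssim\theta^{-1}$. The factor from $I_2$ is $\kappa(\theta+\eta)\lesssim\eta^{-1}$. The factor from $I_3$ is $\kappa(\eta)$ or $\kappa(\zeta)$, and both are $\lesssim\eta^{-1}$.

Insert $\beta_k=\beta_{k-1}+d_k\beta$ in \eqref{Eqn=Four}. The second term gives a good form. Since $b_k$ commutes with $\beta_{k-1}$, we have $b_k^*\beta_{k-1}b_k\le\beta_{k-1}$. So the first term gives at most
\[
Q=\sum_k\tau\big(\beta_{k-1}d_k(x)\alpha_{k-1}d_k(x^*)\big).
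\]
Let $H_k=\tau(\beta_kE_k(x)\alpha_kE_k(x^*))$, so that $|H_k|\le1$. In $H_N-H_0=\sum_k(H_k-H_{k-1})$ expand $E_k=E_{k-1}+d_k$ in all four places. The terms with exactly one $d_k$ vanish. One of the remaining terms is $Q$, and all the others are good forms. Hence $Q\lesssim\theta^{-1}\eta^{-2}$.
\end{proof}

\begin{lem}\label{Lem=Factor}
Let $m\ge0$ and $\Vert y_j\Vert_{1/\eta_j}\le1$ for $1\le j\le m$, where $\eta_j\ge0$ and $\eta=\sum_j\eta_j\le\frac n{n+1}$. There are $\alpha,\beta\ge0$ with $\Vert\alpha\Vert_{1/\eta},\Vert\beta\Vert_{1/\eta}\lesssim1$, and contractions $c_k\in\cM_k$, such that
\[
E_k(y_1)\cdots E_k(y_m)=\alpha_k^{1/2}c_k\beta_k^{1/2},\qquad0\le k\le N.
\]
\end{lem}
\begin{proof}
If $\eta=0$ take $\alpha=\beta=1$. Otherwise choose $l$ such that $\eta'=\frac\eta2-\sum_{j<l}\eta_j$ and $\eta''=\frac\eta2-\sum_{j>l}\eta_j$ are both non-negative. As $\eta'+\eta''=\eta_l$, polar decomposition gives $y_l=y'y''$ with $\Vert y'\Vert_{1/\eta'},\Vert y''\Vert_{1/\eta''}\le1$. By \eqref{Eqn=CS}, $E_k(y_l)$ factors as in the statement with weights $y'y'^*$ and $y''^*y''$.

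We add the other factors one at a time. If $\beta$ is the current right weight, then
\[
|\beta_k^{1/2}E_k(y_j)|^2=|E_k(\beta_k^{1/2}y_j)|^2\le E_k(y_j^*\beta_ky_j)\le E_k(y_j^*\widehat\beta y_j).
\]
So multiplication by $E_k(y_j)$ on the right replaces $\beta$ by $y_j^*\widehat\beta y_j$. The reciprocal exponent of the weight increases by $2\eta_j$. It starts at $2\eta''$ and ends at $\eta$, so \eqref{Eqn=Doob} applies at every step. The left weight is treated in the same way.
\end{proof}

\subsection{Estimates for model operators}

\begin{thm}\label{Thm=Model}
Let $T$ be a model operator, let $1\le p_l<\infty$ with $\frac1p=\sum_l\frac1{p_l}\le1$, and let $\Vert x_l\Vert_{p_l}\le1$. Then
\[
\begin{aligned}
\Vert T(x_1,\ldots,x_n)\Vert_{1,\infty}&\lesssim K(p_1,\ldots,p_n)&&\text{if }p=1,\\
\Vert T(x_1,\ldots,x_n)\Vert_p&\lesssim K(p',p_1,\ldots,p_n)&&\text{if }p>1.
\end{aligned}
\]
\end{thm}
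\begin{proof}
Write $K$ for the constant on the right. Put $\theta_l=1/p_l$ and $\theta_0=1-1/p$, and let $\Vert x_0\Vert_{1/\theta_0}\le1$. Then $\tau(x_0T(x_1,\ldots,x_n))$ is a form in which every index has type $E_k$. For $j\in\cD$ we have $b_{j-1,k}E_{k-1}(x_j)b_{j,k}=0$, so we may change the type of $j$ to $d_k$. For $n=1$ the theorem is therefore contained in Lemma \ref{Lem=Transform}. Let $n\ge2$.

\medskip
\emph{Step 1: notation.} Let $j_*$ be an index with the largest $\theta_j$. Thus $\theta_{j_*}\ge\frac1{n+1}$. Order the other indices as
\[
j_*+1\prec j_*+2\prec\ldots\prec j_*-1\qquad(\text{modulo }n+1).
\]
We write $\theta[i,j]$, $\theta(i,j]$, and so on, for the sums of $\theta_l$ over intervals in this order. Let $\cL=\{j\ne j_*:\theta_j>0\}$. So the index $0$ is left out of $\cL$ when $p=1$. For $i\in\cL$ put
\[
F_i=\prod_{j\preceq i}\theta[j,i]^{-1}\prod_{j\succ i}\theta(i,j]^{-1},
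\]
where, as in the rest of this step, $j$ runs over $\cL$. The factors are the reciprocal lengths of arcs joining one of the points in the definition of $K$ to each of the others. Hence $F_i\le K$. We draw two conclusions.

First, let $I_1\subset I_2\subset\ldots$ be intervals of $\cL$ with $|I_l|=l$. Comparing factor by factor with $F_i$, where $I_1=\{i\}$, we get
\begin{equation}\label{Eqn=K1}
\prod_l\theta(I_l)^{-1}\le K .
\end{equation}
Second, let $u\prec v$ be in $\cL$ and let $\eta=\theta(u,v)$. Then
\begin{equation}\label{Eqn=K2}
G(\theta_u,\eta)G(\theta_v,\eta)P\le K,\qquad\text{where }P=\prod_{j\prec u}\theta[j,v)^{-1}\prod_{j\succ v}\theta(u,j]^{-1}.
\end{equation}
Indeed, for $\eta=0$ the left hand side equals $F_u$. For $\eta>0$ let $v'$ be the predecessor of $v$ in $\cL$. Then
\[
F_u\ge\frac P{\theta_u\eta(\eta+\theta_v)},\qquad F_{v'}\ge\frac P{\theta_v\eta(\eta+\theta_u)},
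\]
and the left hand side of \eqref{Eqn=K2} is at most $(F_uF_{v'})^{1/2}$.

\medskip
\emph{Step 2: two kinds of forms.} It suffices to treat forms $\Lambda$ of the following kinds.
\begin{enumerate}
\item[(A)] The index $j_*$ and one other index $v$ have type $d_k$. All other indices have type $E_k$.
\item[(B)] Two indices $u\prec v$ have type $d_k$, and those strictly between them have type $E_{k-1}$. All other indices, including $j_*$, have type $E_k$.
\end{enumerate}
Indeed, if $j_*\in\cD$ we are in case (A). Otherwise give type $d_k$ to two indices $u\prec u'$ in $\cD$. Starting after $u$, expand $E_k=d_k+E_{k-1}$ successively until a $d_k$ appears. This happens at $u'$ at the latest, so we obtain at most $n$ forms of kind (B).

Define $S\in\cM$ by $\Lambda=\tau(x_0S)$ for all $x_0$. For $p>1$ we must prove $|\Lambda|\lesssim K$. For $p=1$ it suffices, by Remark \ref{Rmk=Scale}, to prove that $S/K$ is tame.

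We record an estimate for case (B). Let $\eta=\theta(u,v)$. By Lemma \ref{Lem=Factor}, and since the coefficients are central in $\cM_{k-1}$, the product of all factors between $d_kx_u$ and $d_kx_v$ equals $\alpha_{k-1}^{1/2}c_k\beta_{k-1}^{1/2}$. Here $c_k\in\cM_{k-1}$ is a contraction and $\Vert\alpha\Vert_{1/\eta},\Vert\beta\Vert_{1/\eta}\lesssim1$. Suppose that $u\ge1$, that $\theta_u>0$, and that $1,\ldots,u-1$ have type $E_k$. Define
\[
L_k^{(u)}=b_{u-1,k}d_k(x_u)\alpha_{k-1}^{1/2},\qquad L_k^{(j)}=b_{j-1,k}E_k\big(x_jL_k^{(j+1)}\big),\quad1\le j<u .
\]
Lemma \ref{Lem=Four} applies, because $\theta_u\le\theta_{j_*}$ and $\theta_u+\eta\le1-\theta_{j_*}$. Together with Corollary \ref{Cor=Stein} it gives
\begin{equation}\label{Eqn=Row}
\Vert L^{(j)}\Vert_{\row}\lesssim G(\theta_u,\eta)\prod_{l=j}^{u-1}\kappa\big(\theta_l+\ldots+\theta_u+\tfrac\eta2\big)
\end{equation}
whenever the arguments of $\kappa$ are less than $1$. If $u<v\le n$ and $\theta_v>0$, put $R_k=\beta_{k-1}^{1/2}d_k(x_v)b_{v,k}E_k(x_{v+1})\cdots E_k(x_n)b_{n,k}$. Then $S=\sum_kL_k^{(1)}c_kR_k$, and symmetrically
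\begin{equation}\label{Eqn=Col}
\Vert R\Vert_{\col}\lesssim G(\theta_v,\eta)\prod_{l=v+1}^n\kappa\big(\tfrac\eta2+\theta_v+\ldots+\theta_l\big).
\end{equation}

\medskip
\emph{Step 3: the case $p>1$.} Rotate the indices so that $j_*=0$. Then $\kappa(\theta)\lesssim1/\theta$ for all $\theta\le1-\theta_0$. In case (A), Lemma \ref{Lem=Chain} with $I_1=\{v\}$ and \eqref{Eqn=K1} give $|\Lambda|\lesssim K$. In case (B), \eqref{Eqn=Row}, \eqref{Eqn=Col} and \eqref{Eqn=K2} give
\begin{equation}\label{Eqn=StrongB}
|\Lambda|\le\Vert L^{(1)}\Vert_{\row}\Vert R\Vert_{\col}\lesssim G(\theta_u,\eta)G(\theta_v,\eta)P\le K .
\end{equation}

\medskip
\emph{Step 4: the case $p=1$, forms of kind {\rm(A)}.} Now $1\le j_*\le n$ and $\theta_{j_*}\ge1/n$. If $I$ is a proper subinterval of $\{1,\ldots,n\}$ containing $j_*$, then its complement $I^c$ is an interval of $\cL$, and $\kappa(\theta(I))\lesssim\theta(I^c)^{-1}$.

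Suppose that $v=0$. By reversal we may assume $j_*<n$. Then
\[
S=\sum_kd_k(z_k)b_{n,k},\qquad z_k=X_k[1,n-1]x_n .
\]
Apply Lemma \ref{Lem=Chain} to intervals growing from $\{j_*\}$ to $[1,n-1]$, and apply \eqref{Eqn=K1} to their complements. We get $\Vert z\Vert_{\Rad,1}\lesssim K$. So $S/K$ is tame by Lemma \ref{Lem=Weak}(ii).

Suppose that $v\ne0$. By reversal we may assume $v>j_*$. Write $S=\sum_kb_{0,k}Y_kZ_k$ with $Z_k=X_k[j_*+1,n]$, and let $1/s=\theta_1+\ldots+\theta_{j_*}$. Choose intervals $I_l$ growing from $\{v\}$ to $[j_*+1,n]$. Lemma \ref{Lem=Chain} gives, for every coefficient $u$,
\[
\Vert(u_kZ_k)_k\Vert_{\Rad,s'}\lesssim\prod_{l=1}^{n-j_*}\theta(I_l)^{-1}.
\]
If $j_*=1$, then $Y_k=d_kx_1$. If $j_*>1$, then $Y_k=E_kz_k$, where $z_k$ is $x_1X_k[2,j_*]$ with the last coefficient replaced by $1$. Lemma \ref{Lem=Chain} for the intervals $[j,j_*]$ then gives
\[
\Vert z\Vert_{\Rad,s}\lesssim\prod_{j=2}^{j_*}\theta([j,j_*]^c)^{-1}.
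\]
The intervals $I_l$, followed by these complements, form a chain as in \eqref{Eqn=K1}. So in both cases the product of the two bounds is $\lesssim K$, and $S/K$ is tame by Lemma \ref{Lem=Weak}(iii).

\medskip
\emph{Step 5: the case $p=1$, forms of kind {\rm(B)}.} If $u\prec0\prec v$, then $x_0$ enters only through Lemma \ref{Lem=Factor}, which allows $\theta_0=0$. So after rotation \eqref{Eqn=StrongB} holds unchanged, and $\Vert S\Vert_1\lesssim K$.

Otherwise we may assume by reversal that $v\preceq0$. This means that $1\le j_*<u\le n$, and that either $u<v\le n$ or $v=0$. Let $z_k=x_1L_k^{(2)}$ and $1/s=\theta_1+\ldots+\theta_u+\eta/2$. In \eqref{Eqn=Row} a factor with $l>j_*$ is $\lesssim\theta[l,v)^{-1}$. For $2\le l\le j_*$ the argument of $\kappa$ lies between $1/n$ and $1-\frac12\theta(u,l-1]$. Hence
\begin{equation}\label{Eqn=z}
\Vert z\Vert_{\row,s}\lesssim G(\theta_u,\eta)\prod_{j=j_*+1}^{u-1}\theta[j,v)^{-1}\prod_{j=1}^{j_*-1}\theta(u,j]^{-1}.
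\end{equation}

Let $u<v\le n$. By \eqref{Eqn=Col}, $\Vert R\Vert_{\col,s'}\lesssim G(\theta_v,\eta)\prod_{j=v+1}^n\theta(u,j]^{-1}$. So $\Vert z\Vert_{\row,s}\Vert R\Vert_{\col,s'}\lesssim K$ by \eqref{Eqn=K2}. Since $S$ is the product of $\row(b_{0,k}E_kz_k)$ and $\col(c_kR_k)$, Lemma \ref{Lem=Weak}(i) shows that $S/K$ is tame.

Let $v=0$. Then the right hand side of \eqref{Eqn=z} is at most $F_u\le K$, and $1/s=1-\eta/2\ge1/2$. We have
\[
S=\sum_kb_{0,k}d_k\big(z_kc_k\beta_{k-1}^{1/2}\big).
\]
By \eqref{Eqn=Doob}, $c_k\beta_{k-1}^{1/2}=c_k'\widehat\beta^{1/2}$ with contractions $c_k'$. Hence \eqref{Eqn=Kh2} gives
\[
\Vert(z_kc_k'\widehat\beta^{1/2})_k\Vert_{\Rad,1}\lesssim\Vert(z_kc_k')_k\Vert_{\Rad,s}\le\Vert z\Vert_{\row,s}\lesssim K .
\]
So $S/K$ is tame by Lemma \ref{Lem=Weak}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Main} {\rm(i), (ii)}]
By Lemma \ref{Lem=Matrices} we may use Proposition \ref{Prop=Reduction}. Apply Theorem \ref{Thm=Model} to each $T_l$. Sum by Lemma \ref{Lem=Sum} if $p=1$, and by the triangle inequality if $p>1$.
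\end{proof}

\section{Optimality and consequences}\label{Sect=Lower}

The passage from absolute value functions to triangular truncations through lacunary spectra is due to Davies \cite{Davies}, and was used for higher orders in \cite{CR1,CR2}. Our test functions modify the classical ones for the Hilbert transform \cite{Pich}, so that they are nearly extremal for several exponents at once.

\begin{proof}[Proof of Theorem \ref{Thm=Main} {\rm(iii)}]
Let $M$ be the supremum in question. Fix $0\le i\le n$, with $i\ge1$ if $p=1$.

\emph{Step 1: triangular truncations.} On $\mathbb C^d$ let $A_j=\varepsilon_j\operatorname{diag}(R^{m+\gamma_j})_{m=1}^d$. Here $R>1$, $\varepsilon_j=\pm1$, and the numbers $\gamma_j\in[0,1)$ are distinct with $\gamma_i=0$. For $t_j=\varepsilon_jR^{m_j+\gamma_j}$ we have
\[
a^{[n]}(t)=\sum_{j=0}^n\varepsilon_j\prod_{l\ne j}\frac{t_j}{t_j-t_l}.
\]
As $R\to\infty$ this tends to the sign of the $t_j$ of largest modulus. If all $\varepsilon_j=1$, the limit is $1$. If only $\varepsilon_i=-1$, the limit is $1-2\chi$, where $\chi$ is the indicator function of $\{m_i>m_j\text{ for all }j\ne i\}$. So the multilinear Schur multiplier with symbol $\chi$ has norm at most $2M$. Let $\Delta_+$ and $\Delta_-$ be the strictly upper and strictly lower triangular truncations. This multiplier is
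\[
\Gamma_i(x_1,\ldots,x_n)=\Delta_+\big(x_1\Delta_+(x_2\cdots\Delta_+(x_i))\big)\cdot\Delta_-\big(\Delta_-(\Delta_-(x_{i+1})x_{i+2}\cdots)x_n\big),
\]
where the first factor is absent for $i=0$ and the second for $i=n$.

\emph{Step 2: transference.} For functions on the unit circle define $\widetilde\Gamma_i(g_1,\ldots,g_n)$ by the same formula, with $\Delta_\pm$ replaced by the projections $P_\pm$ onto the strictly positive and strictly negative frequencies. Let $U$ be the cyclic shift on $\mathbb C^d$ with $U_{m,m+1}=1$. For a trigonometric polynomial $g$, the matrix $\Delta_\pm(g(U))-(P_\pm g)(U)$ has rank and norm bounded independently of $d$. By induction the same holds for $\Gamma_i(g_1(U),\ldots,g_n(U))-\widetilde\Gamma_i(g_1,\ldots,g_n)(U)$. Normalize the trace and let $d\to\infty$. We obtain
\begin{equation}\label{Eqn=Transfer}
\Vert\widetilde\Gamma_i(g_1,\ldots,g_n)\Vert_X\le2M\prod_j\Vert g_j\Vert_{p_j},
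\end{equation}
with $X=L_p$ if $p>1$ and $X=L_{1,\infty}$ if $p=1$. The maps $P_\pm$ are bounded on $L_q$ for $1<q<\infty$ and of weak type $(1,1)$. So \eqref{Eqn=Transfer} extends to all $g_j\in L_{p_j}$.

\emph{Step 3: test functions.} For $0<\epsilon,\delta<1$ consider the zero-free $H^1$-function on the disc
\[
\Omega(z)=\delta^\epsilon\zeta^{\epsilon-1}(\delta+\zeta)^{-2\epsilon},\qquad\zeta=\frac{1-z}{1+z}.
\]
On the circle $\zeta=\mathrm iy$, and normalized arc length is $dy/(\pi(1+y^2))$. There $|\Omega|=\delta^{-1}|y/\delta|^{\epsilon-1}(1+|y/\delta|^2)^{-\epsilon}$ and $|\arg\Omega|=(1-\epsilon)\frac\pi2+2\epsilon\arctan|y/\delta|$. Therefore
\[
1\lesssim\Vert\Omega\Vert_{1,\infty}\le\Vert\Omega\Vert_1\lesssim\epsilon^{-1},\qquad\Big||\arg\Omega|-\frac\pi2\Big|\le\frac{\epsilon\pi}2,\qquad\lim_{\delta\to0}\Omega(0)=0 .
\]
Put $h_\theta=\Omega^\theta-\overline{\Omega^\theta}$ for $0<\theta\le\frac12$ and $h_\theta=\Omega^\theta+\overline{\Omega^\theta}$ for $\frac12<\theta\le1$. Then
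\begin{equation}\label{Eqn=h}
P_+h_\theta=\Omega^\theta-\Omega(0)^\theta,\qquad|h_\theta|\lesssim\theta(1-\theta+\epsilon)|\Omega|^\theta .
\end{equation}
Define
\[
g_j=h_{\theta_{j-1,i}}\,\Omega^{-\theta_{ji}}\quad(j\le i),\qquad g_j=\overline{h_{\theta_{ij}}\,\Omega^{-\theta_{i,j-1}}}\quad(j>i).
\]
By \eqref{Eqn=h} each $g_j$ stays bounded in $L_{p_j}$ as $\delta\to0$, and
\[
\prod_j\Vert g_j\Vert_{p_j}\lesssim\Vert\Omega\Vert_1^{1/p}\prod_{0\le j\le n,\ j\ne i}\theta_{ij}(1-\theta_{ij}+\epsilon).
\]
Evaluate $\widetilde\Gamma_i$ from the inside out, using \eqref{Eqn=h} and the boundedness of $P_\pm$. For fixed $\epsilon$ and $\delta\to0$ this gives
\[
\widetilde\Gamma_i(g_1,\ldots,g_n)=\Omega^{\theta_{0i}}\,\overline{\Omega^{\theta_{in}}}+o(1)\quad\text{in }X .
\]
The main term has modulus $|\Omega|^{1/p}$.

If $p>1$, take $\epsilon=1/p'$. Then $\epsilon\le1-\theta_{ij}$ for all $j$, and \eqref{Eqn=Transfer} gives $M\gtrsim\prod_{j\ne i}\kappa(\theta_{ij})$.

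If $p=1$, take $\epsilon=\theta_{0i}\theta_{in}$ when $i<n$, and $\epsilon=\theta_1/2$ when $i=n$. Then $\epsilon\le1-\theta_{ij}$ for $1\le j\le n$. The factor with $j=0$ is at most $2\epsilon$, which compensates for $\Vert\Omega\Vert_1\lesssim\epsilon^{-1}$. Since $\Vert\Omega\Vert_{1,\infty}\gtrsim1$, we get $M\gtrsim\prod_{1\le j\le n,\,j\ne i}\kappa(\theta_{ij})$.

In both cases we conclude by taking the maximum over $i$.
\end{proof}

\begin{cor}
Let $f\in C^n(\R)$ with $f^{(n)}$ bounded. Let $A$ and $V$ be bounded and self-adjoint, with $V\in\cS_n$. Then
\[
\Big\Vert f(A+V)-\sum_{k=0}^{n-1}\frac1{k!}\frac{d^k}{dt^k}f(A+tV)\Big|_{t=0}\Big\Vert_{1,\infty}\lesssim\Vert f^{(n)}\Vert_\infty\Vert V\Vert_n^n .
\]
\end{cor}
\begin{proof}
The Taylor remainder equals $T^{(A+V,A,\ldots,A)}_{f^{[n]}}(V,\ldots,V)$, see \cite{Coine}. Apply Theorem \ref{Thm=Main}(i) with $p_1=\ldots=p_n=n$.
\end{proof}

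For $n=2$ this remainder need not be of trace class \cite{CLPST}.

\begin{rmk}
Let $n\ge2$. Since the Schatten classes are nested, \eqref{Eqn=Problem} is also bounded when $\sum_lp_l^{-1}>1$ and all $p_l$ are finite. The target does not improve in this range, even for operators of rank one. Indeed, let $\xi\in\mathbb C^d$ be a unit vector with equal coordinates. For $x_1=\xi e_1^*$, $x_n=e_1\xi^*$ and $x_l=e_1e_1^*$ otherwise, we have $\Gamma_n(x_1,\ldots,x_n)=\Delta_+(\xi\xi^*)$. The $k$-th singular value of this matrix has order $1/k$ for $1\le k\le d/2$.

There is also no bound uniform in $\boldA$ if some $p_j=\infty$. With the other variables of rank one and norm one, the operator norm of $\Gamma_j(x_1,\ldots,x_n)$ can be made equal to $\Vert\Delta_+(x_j)\Vert_\infty$, and $\Delta_+$ is not bounded in the operator norm uniformly in $d$.
\end{rmk}

\end{document}
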